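\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Qab}{{\mathbb Q}^{\rm ab}}
\newcommand{\hU}{{\widehat U}_S}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\ord}[2]{{\ell}_{#1}({#2})}

\title[On a problem of Skolem]{On a problem of Skolem:
the profinite solutions of a unit equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a finite set $S$ of primes, let $U_S$ be the group of rational $S$-units. Skolem's exponential local--global conjecture predicts that every solution of $X+Y=1$ in the profinite completion of $U_S$ is rational. We prove that, for every $S$, there are only finitely many profinite solutions, and likewise for every plane curve with no monomial or binomial component. Hence Skolem's conjecture holds for all but finitely many $S$-unit twists of such an equation, whatever the rank. The proof is a study of multiplicative orders. It uses two recent theorems, on the factorization of shifted primes and on the zeros of Dedekind zeta functions.
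\end{abstract}

\maketitle

\section{Introduction}

Given a nonempty finite set of primes $S=\{g_1,\dots,g_r\}$, let $U_S$ be the group of rational numbers
$$
\pm g_1^{e_1}\cdots g_r^{e_r}.
$$
The residue of such a number modulo an integer $m$ prime to $S$ depends only on the sign and on each $e_j$ modulo $\ord{g_j}{m}$, the multiplicative order of $g_j$ modulo $m$. So the residue still makes sense when the exponents lie in $\widehat\Z=\varprojlim\Z/n\Z$. These expressions form a compact group $\hU$, the profinite completion of $U_S$. For $f\in\Z[X,Y]$ and a set $\cP$ of primes disjoint from $S$, let
$$
Z_f(\cP):=\{\xi\in\hU^2:\ f(\xi)\equiv0\ ({\rm mod}\ p)\text{ for all }p\in\cP\}.
$$
This is what remains after the exponents in the equation $f=0$ have been sieved by all primes of $\cP$.

In 1937, Skolem \cite{Sk} conjectured that a purely exponential equation with no solution in integers is already insoluble modulo some integer. (We take the modulus prime to the bases; see \cite{BBL,Ba} for modern accounts.) Applied with the exponents restricted to residue classes, the conjecture says that any $\xi\in\hU^2$ solving $f\equiv0$ to all moduli prime to $S$ is a limit of solutions in $U_S^2$.

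Call $f$ {\em nondegenerate} if it is not constant and each of its irreducible factors over $\C$ has at least three terms. The basic example is $X+Y-1$. By theorems of Mahler \cite{Ma33} and Lang \cite{La60}, a nondegenerate $f$ has finitely many zeros in $U_S^2$. Skolem's conjecture therefore predicts two things: the profinite solutions are finite in number, and they are rational.

The conjecture was proved for equations with two terms by Schinzel \cite{Sc}, and for bases generating a group of rank one by Bartolome, Bilu, and Luca \cite{BBL}. It is also known for special three-term equations of Catalan type, see Hajdu, Luca, and Tijdeman \cite{HLT}. Bert\'ok and Hajdu \cite{BH} obtained it for almost all values of the constant term, using the small values of Carmichael's function found by Erd\H os, Pomerance, and Schmutz \cite{EPS}. For general $S$, however, it seems not to have been known even that the profinite solutions of $X+Y=1$ form a countable set.

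Our main result establishes the first of the two predictions, and it needs only prime moduli.

\begin{thm}
\label{thm:main}
Let $f\in\Z[X,Y]$ be nondegenerate, and let $\cP$ be a set of primes of relative asymptotic density $1$, disjoint from $S$. Then $Z_f(\cP)$ is finite. More precisely, there is a squarefree integer $N=N(f,S,\cP)$ such that the quotient of two distinct members of $Z_f(\cP)$ is never an $N$th power in $\hU^2$.
\end{thm}

We do not prove that the members of $Z_f(\cP)$ are rational, so Skolem's conjecture itself remains open. We do find that it can fail only finitely often, in the following sense.

\begin{cor}
\label{cor:cosets}
With $f,\cP$ as in Theorem~\ref{thm:main}, let $R=|Z_f(\cP)|$, and let $\Gamma$ be any subgroup of $U_S^2$. For each coset $C$ of $\Gamma$ in $U_S^2$, with at most $R$ exceptions, there is a product $m$ of distinct primes of $\cP$ such that $f\equiv0\pmod m$ has no solution in $C$.
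\end{cor}

For example, for all but finitely many $(a,b)\in\Z^2$, the equation $5^a2^u-7^b3^v=1$ in the unknowns $u,v$ is insoluble to some modulus prime to $210$. As another example, take for $\Gamma$ the group of $n$th powers. Then however large $n$ is, a suitable congruence confines the exponent vector to at most $R$ classes modulo $n$.

Harari and Voloch \cite{HV} related Skolem's problem to the Brauer--Manin obstruction for integral points on curves. The analogous question for abelian varieties is Stoll's adelic Mordell--Lang problem \cite[Question~3.12]{St}. In this language, the next corollary says that, ignoring the places in $S\cup\{\infty\}$, only finitely many $S$-integral adelic points of ${\mathbb P}^1\setminus\{0,1,\infty\}$ survive abelian descent. (For what can be done with non-abelian covers and modularity, see Helm and Voloch \cite{HeV}.)

\begin{cor}
\label{cor:descent}
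There are only finitely many families $(x_p)_{p\notin S}$, with $x_p,1-x_p\in\Z_p^\times$, having the following property: for each $k\ge1$ there are $a,b\in\Q^\times$ such that $x_p/a$ and $(1-x_p)/b$ are $k$th powers in $\Q_p$ for all $p\notin S$.
\end{cor}

The proof of Theorem~\ref{thm:main} depends on two results from 2026 preprints, quoted below as Theorems~\ref{thm:zeros} and~\ref{thm:PD}. They are a zero-free half-plane for Dedekind zeta functions, which is much weaker than the Generalized Riemann Hypothesis (GRH), and the Poisson--Dirichlet law for the numbers $p-1$. The second is the reason we work over $\Q$. We make no use of the methods of Thue or Baker, so the argument also gives a new proof that $f$ has finitely many zeros in $U_S^2$.

\subsection{Small orders modulo primes}
\label{sec:orders}

The letters $p,q$ are reserved for primes. For $\delta\in\hU^2$ and $p\notin S$, let $\ord{\delta}{p}$ be the order of the image of $\delta$ in $(\F_p^\times)^2$.

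The idea of the proof is simplest for $X+Y=1$. Suppose that $\xi=(\xi_1,\xi_2)$ and $\delta\xi$ are both solutions and that $\ord{\delta}{p}$ is small, but not $1$. Modulo a prime above $p$, the pair $\delta$ is then a pair $(\zeta_1,\zeta_2)$ of roots of unity of small order. Solving two linear equations, we get
$$
\xi_1\equiv\frac{1-\zeta_2}{\zeta_1-\zeta_2}.
$$
Kummer theory shows that a profinite unit is congruent to such a number for few primes $p$. So we reach a contradiction if $\ord{\delta}{p}$ is small for many $p$.

For a fixed rational base $g\ne0,\pm1$, Hooley's method \cite{Ho} shows on the GRH that the order is usually close to $p$. Kurlberg and Pomerance \cite{KP} showed that orders remain large on many of the unusual moduli where Carmichael's function is large. We need the opposite extreme: primes $p$ for which $\delta$ is divisible by most of $p-1$, but not by all of it.

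Throughout the paper, $\theta=1/1000$. Given a positive integer $n_0$, let $G_\delta(x)$ be the number of primes $p\le x$, $p\notin S$, such that
\begin{equation}
\label{eq:order}
n_0<\ord{\delta}{p}\le x^\theta
\end{equation}
and
\begin{equation}
\label{eq:divisor}
p-1\text{ has a divisor in }[x^{5\theta},x^{10\theta}].
\end{equation}

\begin{thm}
\label{thm:orders}
There is an absolute constant $c>0$ with the following property. Given $S$, $n_0$, and $x_0$, there is a squarefree integer $N$ such that for every $N$th power $\delta\ne1$ in $\hU^2$, either
\begin{itemize}
\item[(a)] $G_\delta(x)\ge c\pi(x)$ for some $x\ge x_0$, or
\item[(b)] $\liminf_{x\to\infty}G_\delta(x)/\pi(x)>0$.
\end{itemize}
\end{thm}

We deduce Theorem~\ref{thm:main} from this result in Section~\ref{sec:main}, and we prove Theorem~\ref{thm:orders} in Section~\ref{sec:orders-proof}.

\section{Some preliminary results}

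Let $\mu$ be the group of all roots of unity, $\mu_k$ its subgroup of order $k$, and $\Qab=\Q(\mu)$. We write $h$ for the absolute logarithmic Weil height and use its basic properties freely, see \cite[Chapter~1]{BG}. In particular, a nonzero algebraic number $\alpha$ of degree $\nu$ has positive valuation at a prime above $p$ for at most $\nu h(\alpha)/\log2$ primes $p$. Its minimal polynomial $F_\alpha\in\Z[T]$ has leading coefficient at most ${\rm e}^{\nu h(\alpha)}$, and by Mahler \cite{Ma64},
\begin{equation}
\label{eq:disc}
\log|{\rm disc}\,F_\alpha|\le\nu\log\nu+2\nu^2h(\alpha).
\end{equation}

We begin with three known algebraic facts. The first is the theorem of Ihara, Serre, and Tate, see \cite{La65}. The second follows from Amoroso and Zannier \cite[Theorem~1.1]{AZ}. The third follows from Wagstaff \cite[Proposition~4.1]{Wa}.

\begin{prop}
\label{prop:facts}
{\rm(i)} An irreducible polynomial in $\C[X,Y]$ with at least three terms has finitely many zeros in $\mu^2$.

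{\rm(ii)} For each $d$ there is some $h_d>0$ such that $h(\beta)\ge h_d$ whenever $\beta\notin\mu\cup\{0\}$ and $[\Qab(\beta):\Qab]\le d$.

{\rm(iii)} If $a=a_0^e$, where $e\ge1$ and $a_0>1$ is an integer that is not a perfect power, then
$$
[\Q(\mu_k,a^{1/k}):\Q]\ge\frac{k\phi(k)}{2(k,e)}.
$$
\end{prop}

The first analytic input is contained in the Main Theorem of Liu \cite{Liu}, which extends the work of OpenAI \cite{QRH} and of Cureton and Thorner.

\begin{thm}
\label{thm:zeros}
For every number field $L$, the Dedekind zeta function $\zeta_L(s)$ has no zero with $\Re s>7/8$.
\end{thm}

\begin{cor}
\label{cor:ideals}
Let $L$ be a number field of degree $n_L$ generated by three numbers of height at most $H$. For $x\ge2$, the number of prime ideals of $L$ of norm at most $x$ is
$$
\ll_H x+x^{9/10}n_L^3.
$$
\end{cor}

\begin{proof}
Some linear combination of the generators with integer coefficients in $[0,n_L^2]$ is a primitive element $\alpha$, and $h(\alpha)\ll_H\log(2n_L)$. The discriminant $d_L$ divides ${\rm disc}\,F_\alpha$, so \eqref{eq:disc} gives $\log|d_L|\ll_Hn_L^3$. By Theorem~\ref{thm:zeros} and \cite[Lemmas~5.4 and~5.6]{LO},
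$$
\frac{\zeta_L'}{\zeta_L}(s)+\frac1{s-1}\ll\log|d_L|+n_L\log(|\Im s|+2)
\qquad(9/10\le\Re s\le2),
$$
with an absolute constant. Moving the line of integration to $\Re s=9/10$, we obtain
$$
\sum_{\mathfrak a}\Lambda(\mathfrak a){\rm e}^{-{\rm N}\mathfrak a/x}
=\frac{-1}{2\pi i}\int_{(2)}\frac{\zeta_L'}{\zeta_L}(s)\Gamma(s)x^s\,ds
=x+O_H(x^{9/10}n_L^3).
$$
The terms on the left are nonnegative, and each prime ideal of norm at most $x$ contributes at least $(\log2)/{\rm e}$.
\end{proof}

The second input was conjectured by Ford, Konyagin, and Luca \cite{FKL} and proved by OpenAI \cite[Theorem~1.1]{PD}.

\begin{thm}
\label{thm:PD}
Choose a prime $p$ uniformly from $[3,x]$. List the prime factors of $p-1$ with multiplicity in decreasing order, continuing the list with $1$'s. As $x\to\infty$, their logarithms divided by $\log(p-1)$ converge, in every finite joint distribution, to the Poisson--Dirichlet law with parameter $1$.
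\end{thm}

Let $\pi(x;m)$ be the number of primes $p\le x$ with $p\equiv1\pmod m$.

\begin{cor}
\label{cor:tuples}
Fix $\eta>0$ and a positive integer $u$, and let $x=t^{(1+2\eta)u}$. Then, as $t\to\infty$,
$$
\sum_{q_1,\dots,q_u}\pi(x;q_1\cdots q_u)\sim(\log(1+\eta))^u\,\pi(x),
$$
where the sum is over ordered $u$-tuples of distinct primes in $(t,t^{1+\eta}]$.
\end{cor}

\begin{proof}
Let $w(n)$ count the prime factors of $n$ in $(t,t^{1+\eta}]$ with multiplicity, and let $W=w(w-1)\cdots(w-u+1)$. The function $W$ is bounded on $[1,x]$. Only $O(x/t)=o(\pi(x))$ integers up to $x$ are divisible by the square of a prime exceeding $t$, so our sum is $\sum_{p\le x}W(p-1)+o(\pi(x))$.

In Theorem~\ref{thm:PD} we may normalize by $\log x$ in place of $\log(p-1)$, since their ratio tends to $1$ in probability. Then $W(p-1)$ is a fixed bounded function of finitely many of the normalized logarithms, continuous off a set that is null for the limit law. So its mean tends to its Poisson--Dirichlet expectation. By Billingsley \cite{Bi}, the mean of $W(n)$ over all $n\le x$ has the same limit. This last mean is
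$$
\frac1x\sum_{q_1,\dots,q_u}\left\lfloor\frac{x}{q_1\cdots q_u}\right\rfloor+o(1),
$$
which tends to $(\log(1+\eta))^u$ by Mertens' theorem, as $q_1\cdots q_u=o(x)$.
\end{proof}

We shall also use the Brun--Titchmarsh inequality in the form
\begin{equation}
\label{eq:BT}
\pi(x;m)\le\frac{2x}{\phi(m)\log(x/m)}\qquad(m<x).
\end{equation}

\section{Proof of Theorem~\ref{thm:main}}
\label{sec:main}

In this section implied constants depend only on $f$ and $S$. For $\zeta=(\zeta_1,\zeta_2)\in\mu^2$, put $f_\zeta(X,Y)=f(\zeta_1X,\zeta_2Y)$. Being nondegenerate, $f$ has positive degree in each variable. Define
$$
R_{\zeta,1}(X)={\rm Res}_Y(f,f_\zeta),\qquad
R_{\zeta,2}(Y)={\rm Res}_X(f,f_\zeta).
$$
These resultants lie in the ideal $(f,f_\zeta)$ of $\Z[\zeta_1,\zeta_2][X,Y]$, and they are nonzero when $f$ and $f_\zeta$ are coprime. They have bounded degree, and their coefficients are algebraic integers with bounded conjugates. So there are $d,H\ge1$, depending only on $f$, such that every root $\alpha$ of a nonzero $R_{\zeta,i}$ satisfies
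\begin{equation}
\label{eq:bounded}
[\Qab(\alpha):\Qab]\le d,\qquad h(\alpha)\le H.
\end{equation}
Moreover, if $\zeta$ has order $n$, then $\alpha$ has degree $O(n)$ over $\Q$.

\subsection{Some lemmas}

We first show that a number satisfying \eqref{eq:bounded} is almost never an $S$-unit times a high power.

\begin{lem}
\label{lem:kummer}
There are a finite set $\cA$ of nonzero algebraic numbers and a constant $k_0$ with the following property. Suppose that $\alpha\ne0$ satisfies \eqref{eq:bounded} and $\alpha\notin\mu\cA$. Then for all $a\in U_S$ and $k\ge1$,
$$
[\Q(\alpha,\mu_k,(\alpha/a)^{1/k}):\Q(\alpha,\mu_k)]\ge k/k_0.
$$
\end{lem}

\begin{proof}
With $h_d$ as in Proposition~\ref{prop:facts}(ii), choose an integer $B>2\log(g_1\cdots g_r)/h_d$, and put $k_0=2B^rH/h_d$. Let $\cA$ be the finite set of positive real numbers $b^{1/v}$, where $1\le v\le B^r$ and $b$ is a positive rational with $h(b)\le B^rH$.

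Let $K=\Q(\alpha,\mu_k)$, and write the degree in the lemma as $k/m$. By Kummer theory, $k/m$ is the order of $\alpha/a$ in $K^\times/K^{\times k}$. Hence $\alpha/a\in\mu\beta^m$ for some $\beta\in K^\times$. Write $a=\pm\prod g_j^{e_j}$. By Dirichlet's box principle there are integers $v,w_1,\dots,w_r$ with $1\le v\le B^r$ and $|ve_j/m-w_j|\le1/B$ for each $j$. The number $\gamma=\beta^v\prod g_j^{w_j}$ lies in $K^\times$, and
\begin{equation}
\label{eq:gamma}
\gamma^m\in\mu\,\alpha^v\prod_jg_j^{mw_j-ve_j}.
\end{equation}
If $m>k_0$, it follows that
$$
h(\gamma)\le\frac{vH}{m}+\frac{\log(g_1\cdots g_r)}{B}<h_d,
$$
so that $\gamma\in\mu$. Then \eqref{eq:gamma} shows that $\alpha^v\in\mu b$ for a positive rational $b$, with $h(b)=vh(\alpha)\le B^rH$. Thus $\alpha\in\mu\cA$, contrary to hypothesis. So $m\le k_0$.
\end{proof}

\begin{lem}
\label{lem:translate}
There is an integer $n_0$ such that if $\zeta\in\mu^2$ has order greater than $n_0$, then $f$ and $f_\zeta$ are coprime and have no common zero in $(\mu\cA)^2$.
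\end{lem}

\begin{proof}
Suppose that $f$ and $f_\zeta$ have a common factor for infinitely many $\zeta$. Then there are irreducible components $C,C'$ of the curve $f=0$ in $(\C^\times)^2$ with $\zeta C=C'$ for infinitely many $\zeta$. The stabilizer of $C$ is thus an infinite algebraic group. So $C$ is a translate of a one-dimensional subtorus, and is defined by a binomial. This contradicts nondegeneracy.

Next, apply Proposition~\ref{prop:facts}(i) to the irreducible factors of $f(a_1X,a_2Y)$, for each $a_1,a_2\in\cA$. We find that the set $E$ of zeros of $f$ in $(\mu\cA)^2$ is finite. If $P\in(\mu\cA)^2$ is a common zero of $f$ and $f_\zeta$, then $P$ and $\zeta P$ both lie in $E$. This leaves finitely many possibilities for $\zeta$.
\end{proof}

The next lemma is a uniform version of a familiar use of Chebotarev's theorem; compare \cite{Sc} and \cite[Section~3]{St}.

\begin{lem}
\label{lem:congruent}
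Let $\alpha$ be as in Lemma~\ref{lem:kummer}, of degree $\nu$ over $\Q$. Uniformly for such $\alpha$, for $\xi\in\hU$, $k\ge1$, and $x\ge2$, the number of primes $p\le x$, $p\notin S$, with
$$
p\equiv1\pmod k,\qquad F_\alpha(\xi)\equiv0\pmod p
$$
is
$$
\ll\frac{\nu x}{k\phi(k)}+x^{9/10}\nu^3k^6.
$$
\end{lem}

\begin{proof}
Write $\xi=a\xi_0^k$, where $\xi_0\in\hU$ and $a\in U_S$ has its exponents in $[0,k)$. Let $L=\Q(\alpha,\mu_k,(\alpha/a)^{1/k})$. This field has degree at most $\nu k^2$. It is generated by three numbers of bounded height, since $h(a)\ll k$. By Lemma~\ref{lem:kummer},
\begin{equation}
\label{eq:degree}
[L:\Q(\alpha)]\gg k\phi(k)/\nu.
\end{equation}

By \eqref{eq:disc}, only $O(\nu^3)$ primes divide the discriminant or the leading coefficient of $F_\alpha$. Let $p$ be any other prime counted in the lemma. Hensel's lemma gives an embedding $\iota:\Q(\alpha)\to\Q_p$ with $\iota(\alpha)\equiv\xi\pmod p$. Then $\iota(\alpha)/a$ is a unit and a $k$th power modulo $p$. As $p\equiv1\pmod k$, the polynomial $T^k-\iota(\alpha)/a$ splits into linear factors over $\Q_p$. So $\iota$ has $[L:\Q(\alpha)]$ extensions to embeddings $L\to\Q_p$, and these give as many distinct prime ideals of $L$ of norm $p$. The result now follows from Corollary~\ref{cor:ideals} and \eqref{eq:degree}.
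\end{proof}

\begin{lem}
\label{lem:few}
Let $n_0$ be as in Lemma~\ref{lem:translate}. Uniformly for $\xi=(\xi_1,\xi_2)\in\hU^2$ and $x\ge2$, there are $O(x^{1-\theta})$ primes $p\le x$, $p\notin S$, that satisfy \eqref{eq:divisor} and for which
$$
f(\xi)\equiv f(z\xi)\equiv0\pmod p
$$
for some $z\in(\F_p^\times)^2$ with order in $(n_0,x^\theta]$.
\end{lem}

\begin{proof}
Put $y=x^\theta$. For each $p$ fix a prime $\mathfrak p$ of $\overline\Q$ above $p$. If $p$ is counted, then $z$ is the reduction modulo $\mathfrak p$ of some $\zeta\in\mu^2$ of the same order. There are at most $y^3$ possibilities for $\zeta$, and we fix one. By Lemma~\ref{lem:translate}, both $R_{\zeta,1}$ and $R_{\zeta,2}$ are nonzero.

Consider the leading coefficients of these two polynomials, together with the nonzero numbers among the $f(\alpha_1,\alpha_2)$ and $f_\zeta(\alpha_1,\alpha_2)$, where $\alpha_i$ runs over the roots of $R_{\zeta,i}$. These are $O(1)$ nonzero algebraic numbers of bounded height and of degree $O(y)$. After discarding $O(y)$ primes $p$, we may assume that none of them has positive valuation at $\mathfrak p$.

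The reduction of $\xi$ is a common zero of $f$ and $f_\zeta$ modulo $\mathfrak p$, so $R_{\zeta,i}(\xi_i)\equiv0\pmod{\mathfrak p}$ for $i=1,2$. The leading coefficients being units at $\mathfrak p$, we have $\xi_i\equiv\alpha_i\pmod{\mathfrak p}$ for some root $\alpha_i$ of $R_{\zeta,i}$, necessarily nonzero. Then $f$ and $f_\zeta$ vanish at $(\alpha_1,\alpha_2)$ modulo $\mathfrak p$, and so by our assumption they vanish there exactly. By Lemma~\ref{lem:translate}, there is an index $i$ with $\alpha_i\notin\mu\cA$. For this index, $F_{\alpha_i}(\xi_i)\equiv0\pmod p$.

There are $O(1)$ choices for $i$ and $\alpha_i$. For each of them we apply Lemma~\ref{lem:congruent}, with $\nu\ll y$ and with $k$ the divisor in \eqref{eq:divisor}. Since $\sum_{k\ge K}1/(k\phi(k))\ll1/K$, the total number of primes is
$$
\ll y^4+y^3\sum_{x^{5\theta}\le k\le x^{10\theta}}
\left(\frac{yx}{k\phi(k)}+x^{9/10}y^3k^6\right)
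\ll x^{1-\theta}+x^{9/10+76\theta}.
$$
As $\theta=1/1000$, this is $O(x^{1-\theta})$.
\end{proof}

\subsection{Conclusion}

Let $C_1=C_1(f,S)$ be the implied constant in Lemma~\ref{lem:few}, and put
$$
E(x)=C_1x^{1-\theta}+|\{p\le x:\ p\notin\cP\}|.
$$
Then $E(x)=o(\pi(x))$. With $c$ as in Theorem~\ref{thm:orders}, choose $x_0\ge2$ so that $E(x)<c\pi(x)$ for all $x\ge x_0$. Let $N$ be given by that theorem for this $x_0$ and for the $n_0$ of Lemma~\ref{lem:translate}.

Suppose that $\xi$ and $\delta\xi$ both lie in $Z_f(\cP)$, where $\delta\ne1$ is an $N$th power. A prime $p\in\cP$ counted by $G_\delta(x)$ is also counted in Lemma~\ref{lem:few}, with $z$ the reduction of $\delta$. Hence
$$
G_\delta(x)\le E(x)\qquad\text{for all }x\ge2.
$$
This contradicts both alternatives in Theorem~\ref{thm:orders}. So $Z_f(\cP)$ meets each coset of the subgroup of $N$th powers at most once. That subgroup has index at most $4N^{2r}$ in $\hU^2$, and Theorem~\ref{thm:main} follows.

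\begin{proof}[Proof of Corollary~\ref{cor:cosets}]
The finitely generated abelian group $U_S^2/\Gamma$ is residually finite, so distinct cosets of $\Gamma$ have disjoint closures in $\hU^2$. At most $R$ of these closures meet $Z_f(\cP)$. Any other closure is compact and is covered by the open sets $\{\xi:f(\xi)\not\equiv0\ ({\rm mod}\ p)\}$, $p\in\cP$. Take for $m$ the product of the primes in a finite subcover.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:descent}]
The valuations of $a$ and $b$ outside $S$ are multiples of $k$, so after removing $k$th powers we may take $a,b\in U_S$. Let $\xi\in\hU^2$ be a limit point of the pairs $(a,b)$ for $k=n!$, as $n\to\infty$. For $p\notin S$ and $j\ge1$, the $n!$th power of a unit is $1$ modulo $p^j$ once $n$ is large. Hence $\xi\equiv(x_p,1-x_p)\pmod{p^j}$ for all such $p,j$. Thus $\xi$ determines the family. It lies in the finite set $Z_{X+Y-1}(\cP)$, where $\cP$ consists of all primes outside $S$.
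\end{proof}

\section{Small orders modulo primes --- the proof}
\label{sec:orders-proof}

We now prove Theorem~\ref{thm:orders}. Fix the absolute constants
$$
\eta=\frac{\theta}{10},\quad
\epsilon=\frac{\theta^3}{4},\quad
u=\left\lceil\frac{16}{\eta\epsilon}\right\rceil,\quad
c=\frac13\left(\frac{\log(1+\eta)}{2u}\right)^u.
$$
Let $t_0>\max(n_0,x_0,2)$ be sufficiently large in terms of $S$, and let $N$ be the product of the primes up to $t_0^{1+\eta}$. Let $\delta\ne1$ be an $N$th power in $\hU^2$. As $N$ is even, both coordinates of $\delta$ have positive sign. Define
$$
\cB=\{q:\ \delta\text{ is not a $q$th power in }\hU^2\}.
$$
If $m$ is a product of distinct primes outside $\cB$, then $\delta$ is an $m$th power, so
\begin{equation}
\label{eq:divides}
\ord{\delta}{p}\mid(p-1)/m\quad\text{whenever }m\mid p-1.
\end{equation}

We measure the density of $\cB$ in the interval $I_t=(t,t^{1+\eta}]$ by
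$$
\rho(t)=\frac1{\sigma(t)}\sum_{q\in I_t\cap\cB}\frac1{q-1},
\qquad\text{where }\sigma(t)=\sum_{q\in I_t}\frac1{q-1}.
$$
Here $\sigma(t)\to\log(1+\eta)$ as $t\to\infty$. On $[t_0,\infty)$, the function $\rho$ is a right-continuous step function. Its jumps are $O(1/t_0)$, and so smaller than $\epsilon$. Also $\rho(t_0)=0$ by the choice of $N$. Thus either $\epsilon\le\rho(t)\le2\epsilon$ for some $t\ge t_0$, or $\rho(t)<\epsilon$ for all $t\ge t_0$. These two cases will give (a) and (b), respectively.

\subsection{The dense case}

Suppose that $t\ge t_0$ and $\epsilon\le\rho(t)\le2\epsilon$, and put $x=t^{(1+2\eta)u}$, so that $x\ge x_0$. In this subsection, $o(1)$ denotes a quantity tending to $0$ as $t\to\infty$ at a rate depending at most on $S$. In particular, the rate does not depend on $\delta$.

{\em First step:} Call a $u$-tuple of primes from $I_t$ {\em typical} if the number of its entries in $\cB$ is at least $1$ and at most $3\epsilon u$. Choose the entries independently, giving $q$ the probability $1/((q-1)\sigma(t))$. The number of entries in $\cB$ is then binomial, with mean in $[\epsilon u,2\epsilon u]$ and variance at most $2\epsilon u$. By Chebyshev's inequality, the tuple is atypical with probability at most $2/(\epsilon u)$.

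If $m=q_1\cdots q_u$ with distinct $q_i\in I_t$, then
\begin{equation}
\label{eq:size}
x^{\eta/2}\le x/m\le x^{2\eta}.
\end{equation}
So by \eqref{eq:BT}, the atypical tuples contribute at most
$$
\frac{4x}{\eta\log x}\cdot\frac{2}{\epsilon u}\,\sigma(t)^u
\le\left(\frac12+o(1)\right)(\log(1+\eta))^u\pi(x)
$$
to the sum in Corollary~\ref{cor:tuples}. An integer below $x$ has fewer than $2u$ prime factors in $I_t$, so each $p$ occurs for at most $(2u)^u$ tuples. We conclude that for at least $(3c/2+o(1))\pi(x)$ primes $p\le x$, $p\notin S$, the number $p-1$ is divisible by the product $m$ of a typical tuple of distinct primes.

{\em Second step:} Let $p$ be such a prime. Each $q_i$ is at most $x^{1/u}\le x^\theta$, while $m\ge x^{1-2\eta}$. So one of the partial products $q_1\cdots q_j$ lies in $[x^{5\theta},x^{10\theta}]$, and \eqref{eq:divisor} holds. Applying \eqref{eq:divides} to the product of those $q_i$ not in $\cB$, and using \eqref{eq:size}, we get
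$$
\ord{\delta}{p}\le\frac{p-1}{m}\prod_{q_i\in\cB}q_i
\le x^{2\eta+3\epsilon}\le x^\theta.
$$

{\em Third step:} It remains to remove the primes with $\ord{\delta}{p}\le n_0$. For each $q\in I_t\cap\cB$, some coordinate of $\delta$ is $a_q$ times a $q$th power, where $a_q\in U_S$ is positive, has its exponents in $[0,q)$, and is not $1$. Let $L_q=\Q(\mu_q,a_q^{1/q})$. This field is generated by numbers of height $O_S(1)$. By Proposition~\ref{prop:facts}(iii), its degree lies between $q(q-1)/2$ and $q^2$.

Each prime $p$ from the first step is $1$ modulo some $q\in I_t\cap\cB$. If $\ord{\delta}{p}\le n_0$, then $\ord{\delta}{p}$ is prime to $q$, since $q>n_0$. Then $\delta$, and with it $a_q$, is a $q$th power modulo $p$. So $p$ splits completely in $L_q$. By Corollary~\ref{cor:ideals}, the number of these primes is
$$
\ll_S\sum_{q\in I_t}\frac{x+x^{9/10}q^6}{q^2}
\ll\frac xt+x^{9/10+5/u}=o(\pi(x)).
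$$

Thus $G_\delta(x)\ge(3c/2+o(1))\pi(x)$, which gives (a) if $t_0$ is large enough.

\subsection{The sparse case}

Now suppose that $\rho(t)<\epsilon$ for all $t\ge t_0$. Here $\delta$ is fixed and $x\to\infty$, and all estimates may depend on $\delta$. For large $t$,
$$
\sum_{q\in I_t\cap\cB}\frac{\log q}{q-1}
\le\epsilon\sigma(t)(1+\eta)\log t
\le\frac32\epsilon\left(\log t^{1+\eta}-\log t\right).
$$
Summing over adjacent intervals $I_t$, the last of which ends at $x$, we find for large $x$ that
\begin{equation}
\label{eq:sparse}
\sum_{q\le x,\ q\in\cB}\frac{\log q}{q-1}\le2\epsilon\log x.
\end{equation}

{\em First step:} We choose a progression in which the order is seldom at most $n_0$. Since $\widehat\Z$ is torsion-free, some coordinate $\prod g_j^{e_j}$ of $\delta^{n_0!}$ has exponents that are not all zero. So there are a prime $q_0$ and an integer $i\ge0$ such that $q_0^i$ divides every $e_j$ but $q_0^{i+1}$ does not. Put
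$$
M=q_0^{i+11},\qquad X=\pi(x)/\phi(M),
$$
and let $a$ be the integer obtained from $\prod g_j^{e_j}$ by reducing each exponent modulo $M$ into $[0,M)$.

If $p\notin S$, $p\equiv1\pmod M$, and $\ord{\delta}{p}\le n_0$, then $a$ is an $M$th power modulo $p$. So $p$ splits completely in $\Q(\mu_M,a^{1/M})$. By Proposition~\ref{prop:facts}(iii), this fixed field has degree at least $\phi(M)q_0^{11}/2\ge1024\phi(M)$. By Chebotarev's theorem, there are at most $\theta X$ such primes $p\le x$ when $x$ is large.

{\em Second step:} Let $\cR$ be the set of primes $p\le x$, $p\notin S$, such that $p\equiv1\pmod M$ and $p-1$ has a prime factor in $[x^{5\theta},x^{10\theta}]$. The Bombieri--Vinogradov theorem gives
$$
\sum_{x^{5\theta}\le q\le x^{10\theta}}\pi(x;Mq)=(\log2+o(1))X.
$$
Each $p$ is counted at most $1/(5\theta)$ times, and $5\log2>3$. So $|\cR|\ge3\theta X$ for large $x$. Every $p\in\cR$ satisfies \eqref{eq:divisor}, and has all prime factors of $p-1$ at most $x^{1-5\theta}$.

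{\em Third step:} Let $b(p)$ be the product of the primes in $\cB$ dividing $p-1$, and let $s(p)$ be the largest squarefull divisor of $p-1$. By \eqref{eq:divides},
$$
\ord{\delta}{p}\le b(p)s(p).
$$
Only $O(x^{1-\theta/4})=o(X)$ integers up to $x$ have a squarefull divisor exceeding $x^{\theta/2}$. As for $b(p)$, the bounds \eqref{eq:BT} and \eqref{eq:sparse} give, for large $x$,
\begin{align*}
\sum_{p\in\cR}\log b(p)
&\le\pi(x)\log q_0+\sum_{\substack{q\le x^{1-5\theta}\\ q\in\cB,\ q\ne q_0}}
\frac{2x\log q}{\phi(M)(q-1)\cdot4\theta\log x}\\
&\le\left(\frac\epsilon\theta+o(1)\right)X\log x.
\end{align*}
Hence $b(p)>x^{\theta/2}$ for at most $(2\epsilon/\theta^2+o(1))X=(\theta/2+o(1))X$ primes $p\in\cR$.

The primes of $\cR$ not excluded in the first or third step satisfy both \eqref{eq:order} and \eqref{eq:divisor}. Therefore
$$
G_\delta(x)\ge\left(3\theta-\theta-\frac\theta2+o(1)\right)X\ge\frac{\theta}{\phi(M)}\pi(x)
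$$
for all large $x$. This is (b), and Theorem~\ref{thm:orders} is proved.

\begin{thebibliography}{99}

\bibitem{AZ}
F. Amoroso and U. Zannier, {\em A relative Dobrowolski lower bound over abelian extensions}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) {\bf 29} (2000), 711--727.

\bibitem{Ba}
P. Bacik, {\em Twisted rational zeros and local-global principles for linear recurrence sequences}, arXiv:2609.16392.

\bibitem{BBL}
B. Bartolome, Yu. Bilu, and F. Luca, {\em On the exponential local-global principle}, Acta Arith. {\bf 159} (2013), 101--111.

\bibitem{BH}
Cs. Bert\'ok and L. Hajdu, {\em A Hasse-type principle for exponential Diophantine equations and its applications}, Math. Comp. {\bf 85} (2016), 849--860.

\bibitem{Bi}
P. Billingsley, {\em On the distribution of large prime divisors}, Period. Math. Hungar. {\bf 2} (1972), 283--289.

\bibitem{BG}
E. Bombieri and W. Gubler, {\em Heights in Diophantine geometry}, Cambridge University Press, 2006.

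\bibitem{EPS}
P. Erd\H os, C. Pomerance, and E. Schmutz, {\em Carmichael's lambda function}, Acta Arith. {\bf 58} (1991), 363--385.

\bibitem{FKL}
K. Ford, S. V. Konyagin, and F. Luca, {\em Prime chains and Pratt trees}, Geom. Funct. Anal. {\bf 20} (2010), 1231--1258.

\bibitem{HLT}
L. Hajdu, F. Luca, and R. Tijdeman, {\em Skolem's conjecture confirmed for a family of exponential equations, III}, J. Number Theory {\bf 224} (2021), 41--49.

\bibitem{HV}
D. Harari and J. F. Voloch, {\em The Brauer--Manin obstruction for integral points on curves}, Math. Proc. Cambridge Philos. Soc. {\bf 149} (2010), 413--421.

\bibitem{HeV}
D. Helm and J. F. Voloch, {\em Finite descent obstruction on curves and modularity}, Bull. Lond. Math. Soc. {\bf 43} (2011), 805--810.

\bibitem{Ho}
C. Hooley, {\em On Artin's conjecture}, J. Reine Angew. Math. {\bf 225} (1967), 209--220.

\bibitem{KP}
P. Kurlberg and C. Pomerance, {\em On a problem of Arnold: the average multiplicative order of a given integer}, Algebra Number Theory {\bf 7} (2013), 981--999.

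\bibitem{LO}
J. C. Lagarias and A. M. Odlyzko, {\em Effective versions of the Chebotarev density theorem}, in Algebraic number fields (A. Fr\"ohlich, ed.), Academic Press, 1977, 409--464.

\bibitem{La60}
S. Lang, {\em Integral points on curves}, Publ. Math. IH\'ES {\bf 6} (1960), 27--43.

\bibitem{La65}
S. Lang, {\em Division points on curves}, Ann. Mat. Pura Appl. (4) {\bf 70} (1965), 229--234.

\bibitem{Liu}
B. Liu, {\em Zero-free half-planes for Hecke $L$-functions over number fields and Quasi-Riemann Hypothesis}, arXiv:2610.26835.

\bibitem{Ma33}
K. Mahler, {\em Zur Approximation algebraischer Zahlen, I}, Math. Ann. {\bf 107} (1933), 691--730.

\bibitem{Ma64}
K. Mahler, {\em An inequality for the discriminant of a polynomial}, Michigan Math. J. {\bf 11} (1964), 257--262.

\bibitem{PD}
OpenAI, {\em The Poisson--Dirichlet law for prime predecessors}, preprint, September 2026, github.com/openai/math.

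\bibitem{QRH}
OpenAI, {\em The Quasi-Riemann Hypothesis: a zero-free half-plane $\Re s>7/8$}, preprint, September 2026, github.com/openai/math.

\bibitem{Sc}
A. Schinzel, {\em On power residues and exponential congruences}, Acta Arith. {\bf 27} (1975), 397--420.

\bibitem{Sk}
Th. Skolem, {\em Anwendung exponentieller Kongruenzen zum Beweis der Unl\"osbarkeit gewisser diophantischer Gleichungen}, Avh. Norske Vid. Akad. Oslo I (1937), no.~12.

\bibitem{St}
M. Stoll, {\em Finite descent obstructions and rational points on curves}, Algebra Number Theory {\bf 1} (2007), 349--391.

\bibitem{Wa}
S. S. Wagstaff, Jr., {\em Pseudoprimes and a generalization of Artin's conjecture}, Acta Arith. {\bf 41} (1982), 141--150.

\end{thebibliography}

\end{document}
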